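# K3 categories with real multiplication as noncommutative projective surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Kuznetsov component of a smooth cubic fourfold is the derived category of a noncommutative projective scheme satisfying Serre vanishing if and only if the cubic is special. The homogeneous coordinate algebra can be chosen to be a coherent Koszul $\mathbb Z$-algebra. For every projective K3 surface $X$ and every real quadratic field we construct a $t$-structure on $D^b(X)$ with real multiplication by this field, and we describe its heart in terms of modules over a coherent Koszul graded algebra. All these $t$-structures arise as limits of Bridgeland stability conditions along periodic geodesics.

## Introduction

The term "noncommutative surface" has two common meanings. For Artin and Zhang [AZ] it is an abelian category built from modules over a graded algebra or, more generally, over a $\mathbb Z$-algebra. In the theory of derived categories it is a triangulated category that behaves like the derived category of a surface. The best known example of the second kind is the Kuznetsov component $\mathrm{Ku}(Y)\subset D^b(Y)$ of a cubic fourfold [Ku], usually called a noncommutative K3 surface. One would like to know when it is also a surface of the first kind.

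One case is understood. The category $\mathrm{Ku}(Y)$ is the derived category of a twisted K3 surface exactly when its numerical Grothendieck group contains a nonzero isotropic class ([Hu], [BLMNPS, Prop. 33.1]). This forces $Y$ to be *special*, that is, $\operatorname{rk}H^{2,2}(Y,\mathbb Z)\ge 2$. But there are infinitely many divisors of special cubics, beginning with those of discriminants $12$ and $20$, whose very general member has no isotropic class. In such a category no object can play the role of a point.

Polishchuk [P1] found noncommutative projective varieties without points. For an elliptic curve $E$ and a quadratic irrationality $\theta$ he considered a non-Noetherian heart in $D^b(E)$, related to holomorphic bundles on the noncommutative torus $T_\theta$. It is preserved by an autoequivalence that multiplies ranks by a real quadratic unit, and it is equivalent to $\operatorname{cohproj}A$ for a coherent graded algebra $A$. He asked for interesting examples of autoequivalences preserving a $t$-structure on other varieties, and for extensions of his results to them.

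We show that real multiplication settles the question about cubic fourfolds. Call a triangulated category *projective* if it has a bounded $t$-structure whose heart contains an ample sequence satisfying Serre vanishing (section 3.1). Our main result, Theorem 3.4, is an analogue of Kodaira's projectivity criterion: *$\mathrm{Ku}(Y)$ is projective if and only if $Y$ is special, and in this case*
$$\mathrm{Ku}(Y)\simeq D^b(\operatorname{cohproj}A)$$
*for a coherent Koszul $\mathbb Z$-algebra $A$.*

The same construction answers Polishchuk's question for K3 surfaces. By Theorem 3.5, *the derived category of every projective K3 surface contains, for every real quadratic field $K$, a heart with real multiplication by $K$ which is equivalent to $\operatorname{cohproj}A$ for a coherent Koszul graded algebra $A$.*

Coherent sheaves on a K3 surface are recovered from stability conditions in the large volume limit, that is, by moving into a cusp ([Br], [Ha]). We move instead to the endpoint of a periodic geodesic. The main difficulty comes from spherical objects, which puncture the space of central charges. Our proof of Serre vanishing needs an ideal triangle free of punctures, and in section 2.1 we find one by an arithmetic argument. In sections 2.2 and 2.3 we construct the heart and prove the vanishing theorem. In section 3 we deduce ampleness from the faithfulness of the integral functor to a moduli space of stable objects.

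The closest earlier work, besides [P1], is [P3]. There $t$-structures are attached to all real boundary points in the case of abelian surfaces, where there are no spherical objects. Limits of Harder–Narasimhan filtrations at boundary points were studied in [LR], and the hyperbolic geometry of stability conditions on K3 surfaces in [Ka]. To pass from an ample sequence to an algebra we use [P2].

One point is left open. For cubic fourfolds the construction gives a $\mathbb Z$-algebra, and we do not prove that it comes from a graded algebra. The final remark says what this would require.

*Convention.* We work over $\mathbb C$, and cubic fourfolds are smooth. We write $\operatorname{Hom}^i(E,G)$ for $\operatorname{Hom}(E,G[i])$.

## 1. Preliminaries on K3 categories

### 1.1. Stability conditions and moduli spaces

By a *K3 category* $\mathcal D$ we mean either $D^b(X)$ for a projective K3 surface $X$, or $\mathrm{Ku}(Y)=\langle\mathcal O,\mathcal O(1),\mathcal O(2)\rangle^\perp$ for a cubic fourfold $Y$. Its Serre functor is $[2]$.

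Let $\Lambda$ be the numerical Grothendieck group with the pairing $(x,y)=-\chi(x,y)$. It is an even lattice of signature $(2,\rho)$, equal to the lattice of Hodge classes in the Mukai Hodge structure $\widetilde H$ of $\mathcal D$. For a K3 surface it contains the isotropic class of a point. For a cubic fourfold it contains the root lattice $A_2$, and $\rho=\operatorname{rk}H^{2,2}(Y,\mathbb Z)-1$ (see [AT]). Thus $Y$ is special if and only if $\Lambda$ is indefinite.

A *root* will always mean a class $\delta\in\Lambda$ with $\delta^2=-2$. Consider the vectors $\Omega\in\Lambda_{\mathbb C}$ whose real and imaginary parts span a positive definite plane orthogonal to no root. They form two connected components, distinguished by orientation. We use the following known results: see [Br, Thm. 1.1], [Yo], [BM] for K3 surfaces, and [BLMS], [BLMNPS, Thms. 29.1, 29.2] for cubic fourfolds.

**Theorem 1.1.** *(i) There is a connected component $\operatorname{Stab}^\dagger$ of the space of stability conditions on $\mathcal D$ with the support property such that the central charge $Z=(\Omega,\cdot)$ makes $\operatorname{Stab}^\dagger$ a covering space of one of these two components, denoted $\mathfrak P_0^+$.*

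*(ii) Let $v\in\Lambda$ be primitive with $v^2\ge0$, and let $\sigma\in\operatorname{Stab}^\dagger$ lie on no wall for $v$. Then the $\sigma$-stable objects of class $v$ and of a given phase form a nonempty smooth projective variety $M$. Let $\Phi:\mathcal D\to D^b(M)$ be the functor given by a quasi-universal family, so that the derived fiber of $\Phi(G)$ at $E$ is a sum of copies of $R\operatorname{Hom}(E,G)$. Then $w\mapsto c_1(\Phi(w))$ is an isomorphism of rational Hodge structures from $v^\perp\subset\widetilde H_{\mathbb Q}$ (from $v^\perp/v$, if $v^2=0$) to $H^2(M,\mathbb Q)$.*

We write $\mathcal P$ for the slicing of a stability condition, and $\phi^-(G)$ for the smallest phase of a Harder–Narasimhan factor of $G$. The class $x$ of a stable object satisfies $x^2\ge-2$, and the categories $\mathcal P(\phi)$ have finite length. For a fixed object, stability is an open condition and semistability is a closed one.

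For K3 surfaces the next lemma is due to Markman and Mehrotra [MM]. We give a proof that covers both cases.

**Lemma 1.2.** *The functor $\Phi$ of Theorem 1.1(ii) is faithful.*

*Proof.* Regarding an endomorphism as a Hochschild chain of length zero gives maps $\tau:\operatorname{Hom}^2(G,G)\to HH_{-2}(\mathcal D)$ that commute with dg functors. The isomorphism of bimodules between $[2]$ and the Serre functor corresponds to a functional $t$ on $HH_{-2}(\mathcal D)$, and the Serre pairing is $(\xi,\xi')\mapsto t(\tau(\xi'\xi))$. Hence for every nonzero $\xi:G\to G'$ there is $\xi':G'\to G[2]$ with $\tau(\xi'\xi)\ne0$. Since
$$\Phi_*\tau(\xi'\xi)=\tau\big(\Phi(\xi')\Phi(\xi)\big),$$
it suffices to show that $\Phi_*$ is injective on $HH_{-2}(\mathcal D)$.

The Hochschild–Kostant–Rosenberg isomorphism, corrected by the square root of the Todd class, identifies $HH_{-2}(\mathcal D)$ with the line $\widetilde H^{0,2}$. It identifies $\Phi_*$ with the cohomological integral transform [MS, Thm. 1.2]. The component $\widetilde H^{0,2}\to H^2(M,\mathcal O_M)$ of this transform is an isomorphism by Theorem 1.1(ii). ∎

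The following fact is standard.

**Lemma 1.3.** *Suppose that along a path of stability conditions $\operatorname{Im}Z$ changes only by positive factors. Then $\mathcal P(0,1]$ and $\mathcal P(1)$ are constant along the path.*

*Proof.* It suffices to compare two points $\sigma,\sigma'$ of the path whose slicings are at distance less than $1/8$. Let $E$ be $\sigma'$-semistable of phase $\phi\in(0,1]$. Its Harder–Narasimhan factors for $\sigma$ lie in $\mathcal P'(\phi-\frac14,\phi+\frac14)$, so they come from a filtration of $E$ in the abelian category $\mathcal P'(\phi-\frac12,\phi+\frac12]$. Therefore the first factor $E_+$ lies in $\mathcal P'(\phi-\frac14,\phi]$ and the last factor $E_-$ lies in $\mathcal P'[\phi,\phi+\frac14)$.

If the $\sigma$-phase of $E_+$ exceeded $1$, we would have $\phi>7/8$ and $\operatorname{Im}Z(E_+)<0\le\operatorname{Im}Z'(E_+)$. If the $\sigma$-phase of $E_-$ were at most $0$, we would have $\phi<1/8$ and $\operatorname{Im}Z(E_-)\le0<\operatorname{Im}Z'(E_-)$. Both are impossible, so $E\in\mathcal P(0,1]$. By symmetry the hearts agree, and $\mathcal P(1)$ is cut out in the heart by $\operatorname{Im}Z=0$. ∎

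### 1.2. Hyperbolic planes of central charges

Let $W\subset\Lambda_{\mathbb Q}$ be a subspace of signature $(2,1)$ that is orthogonal to no root. Write $x_W$ for the orthogonal projection of $x$ to $W$. Since $W^\perp$ is negative definite, $x_W^2\ge x^2$.

Let $\mathbb H$ be the hyperbolic plane of negative lines in $W_{\mathbb R}$. Its geodesics correspond to planes of signature $(1,1)$. We say that a geodesic *passes through* $x\in\Lambda$ if its plane contains $x_W$. A *hole* is a point of $\mathbb H$ of the form $\mathbb R\delta_W$, where $\delta$ is a root.

For $p\in\mathbb H$, a suitably oriented orthonormal basis of $p^\perp\subset W_{\mathbb R}$ defines a vector $\Omega_p$ and a central charge $Z_p=(\Omega_p,\cdot)$. We consider them up to a factor in $\mathbb C^*$. The vector $\Omega_p$ lies in $\mathfrak P_0^+$ if and only if $p$ is not a hole. Hence a simply connected region without holes lifts to $\operatorname{Stab}^\dagger$.

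The next lemma is a form of Bertram's nested wall principle (see [Ma]).

**Lemma 1.4.** *Lift to $\operatorname{Stab}^\dagger$ an arc without holes on a geodesic passing through the class of an object $E$. If $E$ is stable (resp. semistable) at one point of the arc, then it is so at all points.*

*Proof.* Let $n\in W_{\mathbb R}$ be a normal vector to the plane of the geodesic. It lies in $p^\perp$ for all $p$ on the arc. Using the action of $\mathbb C$ on stability conditions, we can arrange that $\operatorname{Im}Z_p=(n,\cdot)$. Then $Z_p(E)$ is real, so $E$ is semistable (resp. stable) if and only if some shift of $E$ is an object (resp. a simple object) of $\mathcal P(1)$. Now apply Lemma 1.3. ∎

Call $p\in\mathbb H$ *$v$-generic* if it is not a hole and there is no decomposition $v=v_1+\dots+v_k$ in $\Lambda$ with $k\ge2$, $v_i^2\ge-2$ and $Z_p(v_i)\in\mathbb R_{>0}Z_p(v)$. A stability condition over such a point lies on no wall for $v$.

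The kernel of $Z_p$ is negative definite. So, as $p$ ranges over a compact set, only finitely many $x\in\Lambda$ with $x^2\ge-2$ have $|Z_p(x)|$ below a given bound. It follows that the holes form a closed discrete set and that the $v$-generic points form an open set.

Let $\Gamma$ be the group of isometries of $\Lambda$ that act trivially on $W^\perp$ and on $\Lambda^*/\Lambda$, and that belong to the identity component of $O(W_{\mathbb R})$. It preserves the set of holes. Call a geodesic *periodic* if it is the axis of a hyperbolic element of $\Gamma$. By the theory of Pell's equation, this means that its plane is rational and anisotropic over $\mathbb Q$. The eigenvalues of the hyperbolic element on this plane are units of a real quadratic field, the *field* of the geodesic. A periodic geodesic containing no holes stays at a positive distance from the set of holes.

## 2. Periodic geodesics and related $t$-structures

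### 2.1. Frames

We need a periodic geodesic near which the stable objects of some class cross no walls. A *frame* consists of a subspace $W$ as above, a periodic geodesic $\ell\subset\mathbb H$, and a primitive vector $v\in\Lambda\cap W$ with $v^2\ge0$, subject to two conditions.

(a) The projection of $v$ to the plane of $\ell$ has negative square.

(b) There are a convex open set $U\subset\mathbb H$ without holes, an $\epsilon$-neighborhood $S\subset U$ of $\ell$, and a connected set $B\subset U$ of $v$-generic points, such that every point of $S$ lies on a geodesic that passes through $v$ and meets $B$.

**Proposition 2.1.** *If $\Lambda$ contains a primitive isotropic vector $v$, then for every real quadratic field $K$ there is a frame $(W,\ell,v)$ such that the field of $\ell$ is $K$.*

*Proof.* Choose an isotropic $f\in\Lambda_{\mathbb Q}$ with $(v,f)=-1$. The roots orthogonal to $v$ define a locally finite set of hyperplanes in the positive cone of $\langle v,f\rangle^\perp$. Choose $H\in\Lambda$ in this cone and off these hyperplanes, and put $h=H^2$. Replacing $H$ by a multiple, assume that $2hf\in\Lambda$. The subspace $W=\langle v,f,H\rangle$ is orthogonal to no root.

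For $x\in\Lambda$ consider the integers
$$a=-(v,x),\qquad j=(H,x),\qquad b=-2h(f,x).$$
Then $h\,x_W^2=j^2-ab$, so $x^2\ge-2$ implies $ab-j^2\le2h$. Identify $\mathbb H$ with the upper half-plane by sending $\tau$ to the line spanned by $(a,j,b)=(1,\operatorname{Re}\tau,|\tau|^2)$. All holes satisfy $\operatorname{Im}\tau\le\sqrt{2h}$.

Let $K=\mathbb Q(\sqrt D)$ with $D$ a positive integer. Take a prime $p\equiv-1\pmod{8\cdot(2h)!}$. By quadratic reciprocity, $-1,\dots,-2h$ are nonresidues modulo $p$. Put $R=p^2D$. The semicircle $\ell=\{|\tau|^2=R\}$ corresponds to the plane $b=Ra$, on which the quadratic form is proportional to $j^2-Ra^2$. So $\ell$ is periodic with field $K$. Condition (a) holds because $v$ is isotropic and does not lie in this plane.

Consider the closed ideal triangle
$$\Delta=\{\tau:(\operatorname{Re}\tau)^2\le R\le|\tau|^2\}.$$
A hole in $\Delta$ would give $j^2\le Ra^2\le ab$ with $a\ne0$, hence $1\le Ra^2-j^2\le2h$. This is impossible modulo $p$. Two cusps of $\Delta$ are asymptotic to $\ell$, and the third rises above all holes. Therefore some $\epsilon$-neighborhood $U$ of $\Delta$ contains no holes. It is convex, and it contains the upward vertical ray from each of its points.

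The geodesics through $v$ are the vertical lines. Thus (b) holds with $B=U\cap\{\operatorname{Im}\tau>2\sqrt h\}$, once we check that the points of $B$ are $v$-generic. Up to a scalar and complex conjugation, $Z_\tau(x)=a\tau^2-2j\tau+b$, so that $Z_\tau(v)=2h$. Suppose that $x^2\ge-2$ and $0<Z_\tau(x)<2h$. Then $j=a\operatorname{Re}\tau$ and
$$aZ_\tau(x)=ab-j^2-a^2(\operatorname{Im}\tau)^2.$$
For $a\ne0$ the right side is less than $-2h|a|$, a contradiction. Hence $a=j=0$ and $x=cv+n$ with $0<c<1$ and $n\in W^\perp$. By the choice of $H$, $x$ is not a root, so $n=0$. This contradicts the primitivity of $v$. ∎

**Proposition 2.2.** *If $\Lambda$ is indefinite, has no nonzero isotropic vectors, and contains $A_2$, then a frame exists.*

*Proof.* *Step 1. The subspace $W$.* Let $\omega=e^{2\pi i/3}$. Identify $A_2^*$ with $\mathbb Z[\omega]$ equipped with the form $\frac23|\alpha|^2$, so that $A_2=\sqrt{-3}\,\mathbb Z[\omega]$. Write $x\in\Lambda$ as $(\alpha,b)$ with $\alpha\in\mathbb Z[\omega]$ and $b\in A_2^\perp\otimes\mathbb Q$. The vectors $b$ that occur form a nonzero lattice $\Lambda'$ with the positive definite form $q(b)=-\frac32b^2$, and
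$$x^2=\tfrac23\big(|\alpha|^2-q(b)\big).$$
Since $\Lambda$ is even, $q(b)$ is an integer congruent to $|\alpha|^2$, hence to $0$ or $1$, modulo $3$. Since $\Lambda_{\mathbb Q}$ is anisotropic, $q(b)$ is not a norm from $\mathbb Z[\omega]$ when $b\neq0$. As $1,3,4$ are norms, $q(b)\ge6$ for $b\ne0$.

Let $b_1$ be a shortest nonzero vector of $\Lambda'$, and let $W$ be spanned by $A_2$ and $b_1$. If $b\in\Lambda'\setminus\mathbb Zb_1$, then the component of $b$ orthogonal to $b_1$ has $q\ge\frac34q(b_1)\ge\frac92$. Hence a root $\delta\notin W$ satisfies $\delta_W^2\ge-2+3>0$. So no root is orthogonal to $W$, and all holes come from roots in $W$.

We use the Klein model, in which the line through $(\alpha,kb_1)$ is the point $\alpha/(k\sqrt{q(b_1)})$ of the unit disc. Every hole has the form
$$\alpha/\sqrt n,\quad\text{where }\alpha\in\mathbb Z[\omega]\text{ and }n=|\alpha|^2+3\text{ is not a norm}.\tag{2.1}$$

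*Step 2. Two triangles without holes.* Let $\ell_j$ be the diameter with endpoints $\pm\omega^j$, for $j=0,1,2$. These geodesics are periodic. They contain no point (2.1): otherwise $\alpha=m\omega^j$ with $m\in\mathbb Z$, and $n=|m+\sqrt{-3}|^2$ is a norm.

Let $\Delta$ be the closed ideal triangle with vertices $1,\omega,\omega^2$. If a point (2.1) lies in $\Delta$, then the numbers $x_j=\sqrt n+2\operatorname{Re}(\omega^j\alpha)$ are nonnegative, and
$$x_0x_1+x_1x_2+x_2x_0=3n-3|\alpha|^2=9.$$
Their differences are traces of elements of $(1-\omega)\mathbb Z[\omega]$, so they are divisible by $3$. They are nonzero because the point lies on no $\ell_j$. Hence the product of the two largest $x_j$ is at least $18$, a contradiction. The set (2.1) is symmetric about the origin, so $-\Delta$ contains no holes either.

Put $\Xi=\Delta\cup(-\Delta)\cup\ell_0\cup\ell_1\cup\ell_2$. Every cusp of $\pm\Delta$ is asymptotic to some $\ell_j$. Therefore $\Xi$, and with it $\Gamma\Xi$, is at distance greater than $3\epsilon$ from the holes, for some $\epsilon>0$.

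*Step 3. Making one side periodic.* Choose $g_j\in\Gamma$ with axis $\ell_j$ and attracting point $\omega^j$. For large $k$ the elements $g_1^kg_2^{-k}$ and $g_2^{-k}g_1^k$ are hyperbolic. Their axes $\gamma_k$ and $\gamma_k'$ converge to the sides $\gamma=(\omega,\omega^2)$ and $-\gamma$ respectively, and
$$\gamma_k=g_1^k\gamma_k'=g_2^k\gamma_k'.$$
So for large $k$ and $j=1,2$ we can choose $p_j\in\gamma_k$ within $\epsilon$ of both $\gamma$ and $\ell_j$, and $p_j'\in\gamma_k'$ within $\epsilon$ of both $-\gamma$ and $\ell_j$. The five points
$$g_2^kp_2',\quad p_2,\quad p_1,\quad g_1^kp_1',\quad g_1^kp_2'$$
lie on $\gamma_k$, and $g_1^kg_2^{-k}$ takes the first to the last. The four consecutive pairs lie within $\epsilon$ of $\ell_2$, $\gamma$, $\ell_1$ and $g_1^k(-\gamma)$ respectively. Since the distance to a geodesic is convex, a full period of $\gamma_k$ lies within $\epsilon$ of $\Gamma\Xi$. Thus $\gamma_k$ is at distance greater than $2\epsilon$ from the holes.

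Let $\Delta_k$ be the ideal triangle with side $\gamma_k$ and opposite vertex $1$. Then $\Delta_k=\iota_k\Delta$, where the isometries $\iota_k$ fix the vertex $1$ and tend to the identity. The triangle $\Delta$ is the union of a compact set, a set within $\epsilon$ of $\gamma$, and a set within $\epsilon$ of the ray $[0,1)$. For large $k$, the isometry $\iota_k$ moves the points of the compact set and of the ray by less than $\epsilon$. Hence the $\epsilon$-neighborhood $U$ of $\Delta_k$ contains no holes. Fix such a $k$, large enough that $[0,1)\subset\Delta_k$. Put $\ell=\gamma_k$ and let $S$ be its $\epsilon$-neighborhood.

*Step 4. The vector $v$.* The vector $v_0=(3,0)\in A_2$ has square $6$, so it is primitive. The center of the disc is $v_0$-generic. Indeed, the central charge there is proportional to $\alpha$ or to $\bar\alpha$, so a decomposition of $v_0$ would contain a summand $(1,b)$. Then $q(b)\equiv1\pmod3$, so $b\neq0$ and $q(b)\ge6$, and this summand has square less than $-2$.

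Let $B_0$ be a disc of $v_0$-generic points around the center, of radius less than $\epsilon$. The geodesics through $v_0$ are the horizontal chords. As $m\to+\infty$, the sets $g_0^{-m}S$ shrink to the boundary point $-1$. So for large $m$ every horizontal chord meeting $g_0^{-m}S$ meets $B_0$. Condition (b) then holds for $v=g_0^mv_0$ and $B=g_0^mB_0\subset U$.

Represent the endpoints of $g_0^{-m}\ell$ by isotropic vectors $w_\pm$ with $(w_+,w_-)<0$. Both endpoints lie in the left half-disc, so the numbers $(v_0,w_\pm)$ have the same sign. The projection of $v_0$ to $\langle w_+,w_-\rangle$ has square $2(v_0,w_+)(v_0,w_-)/(w_+,w_-)<0$, which gives (a). ∎

### 2.2. The $t$-structure associated with a frame

Fix a frame $(W,\ell,v)$. Choose real linear forms $r,d,s$ on $\Lambda$ that vanish on $W^\perp$, such that $d=0$ is the plane of $\ell$ and
$$x_W^2=d(x)^2-2r(x)s(x).$$
This plane is rational and anisotropic. Hence
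$$d(\Lambda)\subset\mathbb R\text{ and }(r,s)(\Lambda)\subset\mathbb R^2\text{ are discrete, and }r(x)=0\text{ implies }s(x)=0\text{ for }x\in\Lambda.\tag{2.2}$$
By (a) we have $r(v)s(v)>0$, and then $d(v)\ne0$ because $v^2\ge0$. Changing signs, we arrange that
$$r(v)>0,\qquad s(v)>0,\qquad d(v)<0.$$

For $z$ in the upper half-plane put
$$Z_z=-\tfrac12z^2r+zd-s.$$
This identifies $\mathbb H$ with the upper half-plane and $\ell$ with the imaginary axis. Interchanging $r$ and $s$ reverses the orientation, so we may assume that these central charges have the orientation of $\mathfrak P_0^+$. Shrinking $S$, we may assume that
$$S=\{z:|\operatorname{Re}z|<c\operatorname{Im}z\},\qquad 0<c<1.$$
Fix a continuous lift $(\sigma_z)_{z\in S}$ of $(Z_z)$ to $\operatorname{Stab}^\dagger$. Fix also $g\in\Gamma$ with axis $\ell$, such that
$$r\circ g=\lambda r,\qquad d\circ g=d,\qquad s\circ g=\lambda^{-1}s,\qquad\lambda>1.$$

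On the axis we have $Z_{it}=\frac12t^2r-s+itd$. By Lemma 1.3 the heart $\mathcal B$ of $\sigma_{it}$ does not depend on $t>0$, and neither does its subcategory $\mathcal B_0=\mathcal P(1)$ of objects with $d=0$. A nonzero object of $\mathcal B_0$ satisfies $\frac12t^2r<s$ for all $t$. By (2.2) it has $r<0$.

The category $\mathcal B$ is Noetherian. Indeed, $d$ stabilizes along an increasing chain $G_1\subset G_2\subset\dots\subset G$, say at $G_k$. The objects $G_j/G_k$ then lie in the maximal subobject of $G/G_k$ belonging to $\mathcal B_0$, which has finite length.

Define two full subcategories of $\mathcal B$:
$$\mathcal T=\{G:\text{all nonzero quotients of }G\text{ have }r<0\},$$
$$\mathcal F=\{G:\text{all subobjects of }G\text{ have }r\ge0\}.$$
Note that $\mathcal B_0\subset\mathcal T$, so nonzero objects of $\mathcal F$ have $d>0$. Call an object *eventually stable* if it is $\sigma_{it}$-stable for all $t\gg0$.

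**Proposition 2.3.** *$(\mathcal T,\mathcal F)$ is a torsion pair in $\mathcal B$. Each of $\mathcal T$ and $\mathcal F$ is generated under extensions by its eventually stable objects.*

*Proof.* The subcategory $\mathcal T$ is closed under quotients and extensions. Since $\mathcal B$ is Noetherian, it is a torsion class. Clearly $\mathcal F\subset\mathcal T^\perp$. If $G\notin\mathcal F$, choose a subobject $G'$ with $r(G')<0$ and with $d(G')$ minimal. A nonzero quotient of $G'$ with $r\ge0$ would have $d>0$, and its kernel would contradict the minimality. So $G'\in\mathcal T$, and therefore $\mathcal F=\mathcal T^\perp$.

We prove the second assertion by induction on $d(G)$. The Harder–Narasimhan polygon of $G$ for $\sigma_i$ gives a constant $C$ such that $\frac12r(G')-s(G')\ge-C$ for all $G'\subset G$. Thus
$$\operatorname{Re}Z_{it}(G')\ge\tfrac12(t^2-1)\,r(G')-C.\tag{2.3}$$
If $d(G)>0$, a proper subobject with $d(G')=d(G)$ never destabilizes $G$, because the quotient has phase $1$. So $G$ is $\sigma_{it}$-stable provided that every nonzero subobject with $d(G')<d(G)$ satisfies $d(G')>0$ and
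$$\frac{\operatorname{Re}Z_{it}(G')}{d(G')}>\frac{\operatorname{Re}Z_{it}(G)}{d(G)}.\tag{2.4}$$

Let $G\in\mathcal F$ be nonzero. If $G$ has a nonzero proper quotient in $\mathcal F$, we apply induction. Otherwise all proper quotients lie in $\mathcal T$, so $r(G')>r(G)$ for all nonzero proper subobjects $G'$. If $r(G)>0$, then for $d(G')<d(G)$ the difference $r(G')/d(G')-r(G)/d(G)$ is bounded below by a positive constant. Hence (2.3) gives (2.4) for $t\gg0$.

If $r(G)=0$, then $s(G)=0$, and a subobject violating (2.4) satisfies
$$0<\tfrac12t^2r(G')\le s(G')\le\tfrac12r(G')+C.$$
For $t\ge2$ this confines $(r(G'),s(G'))$ to a fixed bounded set, which is finite by (2.2). Each of its points satisfies the inequality only for bounded $t$. So $G$ is eventually stable in this case too.

Let $G\in\mathcal T$. Objects of $\mathcal B_0$ have finite length, and the simple ones are stable for all $t$. Dividing by the maximal subobject in $\mathcal B_0$, we may assume that $G\ne0$ and that all nonzero subobjects have $d>0$. If $G$ has a nonzero subobject in $\mathcal T$ with smaller $d$, we apply induction. Otherwise every subobject with smaller $d$ lies in $\mathcal F$. Then the left side of (2.4) is bounded below by (2.3), while the right side tends to $-\infty$. ∎

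Let $\mathcal C\subset\mathcal D$ be the extension closure of $\mathcal F$ and $\mathcal T[-1]$. By [HRS] it is the heart of a bounded $t$-structure. The function $r$ is nonnegative on $\mathcal C$ and plays the role of the rank. A nonzero object of $\mathcal C$ with $r=0$ lies in $\mathcal F$, so it has $d>0$ and $s=0$.

### 2.3. The vanishing theorem

To kill $\operatorname{Hom}^1$ by Serre duality we need phases that differ by more than $1$. We obtain such a gap by moving off the axis. Fix $0<\eta<1/4$ so small that $\zeta=e^{\pi i(1/2+\eta)}$ satisfies $|\operatorname{Re}\zeta|\le\frac c2\operatorname{Im}\zeta$.

**Lemma 2.4.** *For every nonzero $G\in\mathcal C$ one has $\phi^-(G)>\eta$ with respect to $\sigma_{t\zeta}$, for all $t\gg0$.*

*Proof.* The conclusion is preserved by extensions. By Proposition 2.3 we may assume that $G$ is eventually stable and lies in $\mathcal F$ or in $\mathcal T[-1]$.

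If $r(G)=0$, then $Z_z(G)=z\,d(G)$, and the semicircles $|z|=t$ pass through the class of $G$. By Lemma 1.4, for large $t$ the object $G$ is $\sigma_{t\zeta}$-stable of phase $\frac12+\eta$.

Suppose that $r(G)>0$. Write
$$Z_z(G)=-\tfrac12r(G)\big((z-\mu)^2-\kappa\big),\qquad\mu=d(G)/r(G),\quad\kappa\in\mathbb R.$$
Choose $T>0$ with $T^2+\kappa>0$ and $|\mu|<cT/3$. On the half-plane $\operatorname{Im}z\ge T$ let $\psi(z)$ be the continuous branch of $\frac1\pi\arg Z_z(G)$ that vanishes for $\operatorname{Re}z=\mu$. As $t\to\infty$ we have $\psi(it)\to0$ and $\psi(t\zeta)\to2\eta$. The $\sigma_{it}$-phase of $G$ lies in $(-1,1]$, so it equals $\psi(it)$ for large $t$.

We claim the following.

$(*)$ *Let $\xi=i$ or $\xi=\zeta$. For $t\gg0$, the geodesic through $t\xi$ and the class of $G$ contains an arc in $S\cap\{\operatorname{Im}z\ge T\}$ joining $t\xi$ to a point $z_t$, and $z_t\to\mu+iT$.*

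Write $z=\mu+x+iy$. The geodesics through the class of $G$ are the line $x=0$, for which the claim is clear, and the semicircles $x^2+y^2+\kappa=2mx$. For large $t$ the point $t\xi$ satisfies $|x|\le\frac23cy$ and $x^2<y^2+\kappa$. Hence it lies on the branch
$$|x|=|m|-\sqrt{m^2-\kappa-y^2},$$
and $|m|\to\infty$ as $t\to\infty$. The right side is convex in $y$, and its value at $y=T$ tends to $0$. So $|x|\le\frac23cy$ on the whole arc from height $T$ to $t\xi$. This arc lies in $S$, which proves $(*)$.

By $(*)$ with $\xi=i$ and Lemma 1.4, $G$ is stable of phase $\psi(z_t)$ at $z_t$. Hence it is semistable of phase $0$ at $\mu+iT$. Let $G'$ be one of its stable factors there. Since $\operatorname{Im}Z_{\mu+iy}=y(d-\mu r)$, we have $d(G')=\mu\,r(G')$. If $r(G')$ were zero, (2.2) would make the central charge of $G'$ vanish. So
$$Z_z(G')=-\tfrac12r(G')\big((z-\mu)^2-\kappa'\big)$$
for some $\kappa'$.

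By Lemma 1.4, $G'$ remains stable of phase $0$ along the ray $\mu+iy$, $y\ge T$. Thus $r(G')>0$ and $T^2+\kappa'>0$, and $(*)$ applies to $G'$ as well. By openness of stability, $(*)$ with $\xi=\zeta$, and Lemma 1.4, the object $G'$ is $\sigma_{t\zeta}$-stable for $t\gg0$. Its phase tends to $2\eta$. Since $G$ is an extension of finitely many such objects, the lemma follows. ∎

For $n\in\mathbb Z$ let $\mathcal M_n$ be the set of isomorphism classes of $\sigma_i$-stable objects of class $g^nv$ with phase in $(-1,0)$.

**Lemma 2.5.** *The objects of $\mathcal M_n$ are $\sigma_z$-stable for all $z\in S$, and up to even shifts they are the only $\sigma_z$-semistable objects of class $g^nv$. They belong to $\mathcal C$. They are parametrized by a variety $M_n$ as in Theorem 1.1(ii).*

*Proof.* Extend the lift $\sigma_z$ from $S$ to the convex set $g^nU$. Over $g^nB$, stability and semistability coincide for objects of class $g^nv$. So the set of stable objects of this class is constant on the connected set $g^nB$, and Theorem 1.1(ii) applies to it. By (b), every point of $S$ is joined to $g^nB$ by an arc in $g^nU$ of a geodesic through $g^nv$. Lemma 1.4 now gives the first and the last assertions.

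For $E\in\mathcal M_n$ the object $E[1]\in\mathcal B$ is $\sigma_{it}$-stable, and its phase tends to $1$ as $t\to\infty$. The same limit holds for the phase of every nonzero quotient. For a nonzero object of $\mathcal B$ with $r\ge0$ the limit is $0$ or $\frac12$. Hence $E[1]\in\mathcal T$. ∎

Say that $G\in\mathcal C$ is *$n$-regular* if $\operatorname{Hom}^j(E,G)=0$ for all $j\ne0$, all $k\le n$ and all $E\in\mathcal M_k$.

**Theorem 2.6.** *(i) Every $G\in\mathcal C$ is $n$-regular for some $n$. If $G\ne0$, then $\operatorname{Hom}(E,G)\ne0$ for all $E\in\mathcal M_n$ with $n\ll0$.*

*(ii) There is $a\ge1$ such that for all $m$ the objects of $\mathcal M_m$ are $(m-a)$-regular.*

*Proof.* Let $\varphi(z)$ be the $\sigma_z$-phase of the objects of $\mathcal M_0$. Since $Z_z(g^nv)=\lambda^{-n}Z_{\lambda^nz}(v)$, the objects of $\mathcal M_n$ have phase $\varphi(\lambda^nz)$. We have $Z_z(v)\to-s(v)<0$ as $z\to0$, and $Z_z(v)\sim-\frac12z^2r(v)$ as $z\to\infty$. As $\varphi(it)\in(-1,0)$, it follows that
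$$\lim_{t\to0}\varphi(t\zeta)=-1,\qquad\lim_{t\to\infty}\varphi(t\zeta)=2\eta.$$
Choose $t_0>0$ such that $\varphi(t\zeta)<-1+\eta$ for $t\le t_0$.

Suppose that $G\in\mathcal C$ has $\phi^-(G)>\eta$ at $t\zeta$, and let $E\in\mathcal M_n$ with $\lambda^nt\le t_0$. For $j\ge1$ the phase of $E[2-j]$ is less than $\eta$, so
$$\operatorname{Hom}^j(E,G)=\operatorname{Hom}(G,E[2-j])^*=0.$$
For $j<0$ the vanishing holds because $E$ and $G$ lie in the same heart. Together with Lemma 2.4 this proves the first part of (i).

For (ii), choose $t_1$ with $\varphi(t_1\zeta)>\eta$ and $a\ge1$ with $\lambda^{-a}t_1\le t_0$. Then apply the same argument to $G\in\mathcal M_m$ with $t=\lambda^{-m}t_1$.

Finally, for $E\in\mathcal M_n$ we have
$$\chi(E,G)=\lambda^{-n}s(v)r(G)-d(v)d(G)+\lambda^nr(v)s(G).\tag{2.5}$$
If $r(G)>0$, this is positive for $n\ll0$. If $r(G)=0$ and $G\ne0$, it equals $-d(v)d(G)>0$. ∎

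From now on we replace $g$ by $g^a$, so that the objects of $\mathcal M_m$ are $(m-1)$-regular.

## 3. Ample sequences and projectivity

### 3.1. Construction of a polarization

Let $\mathcal A\subset\mathcal D$ be the heart of a bounded $t$-structure. A sequence $(L_n,n\in\mathbb Z)$ of objects of $\mathcal A$ is a *polarization* if for every $G\in\mathcal A$ the following conditions hold.

(P1) For $n\ll0$ one has $\operatorname{Hom}^j(L_n,G)=0$ for all $j\ne0$.

(P2) For every $m$, the object $G$ is a quotient of a finite direct sum of objects $L_n$ with $n\le m$.

We call $\mathcal D$ *projective* if some heart has a polarization.

The $\mathbb Z$-algebra $A$ of the sequence has components $A_{jk}=\operatorname{Hom}(L_j,L_k)$ for $j<k$, and $A_{jj}=\mathbb C$. We write $P_k=\bigoplus_jA_{jk}$ for its indecomposable projective right modules. The algebra is *Koszul* if the simple quotient of each $P_k$ has a resolution whose $j$-th term is a finite sum of copies of $P_{k-j}$. The category $\operatorname{cohproj}A$ is the quotient of the category of coherent right $A$-modules by the finite-dimensional ones.

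A polarization is an ample sequence in the sense of [P2]. By [P2, Prop. 2.3 and Thm. 2.4], the algebra $A$ is right coherent, and there is an equivalence $\mathcal A\simeq\operatorname{cohproj}A$ taking $L_k$ to $P_k$. Moreover, by (P1) and (P2), every element of $\operatorname{Hom}^j(G,G')$ with $j>0$ and $G,G'\in\mathcal A$ is killed by some surjection onto $G$. Hence [BBD, Prop. 3.1.16] gives
$$\mathcal D\simeq D^b(\mathcal A)\simeq D^b(\operatorname{cohproj}A).\tag{3.1}$$
In particular, $\operatorname{cohproj}A$ has cohomological dimension $2$ and satisfies Serre duality.

We return to the heart $\mathcal C$ associated with a frame.

**Lemma 3.1.** *Let $G\in\mathcal C$ be $n$-regular, and let $E'\in\mathcal M_k$ with $k<n$. Then $\operatorname{Hom}(E',G)$ is spanned by compositions $E'\to E\to G$ with $E\in\mathcal M_n$.*

*Proof.* By Serre duality, a functional that vanishes on these compositions is a morphism $\xi:G\to E'[2]$ such that $\xi f=0$ for all $E\in\mathcal M_n$ and all $f:E\to G$. Consider the functor $\Phi:\mathcal D\to D^b(M_n)$. For every $E\in\mathcal M_n$, the spaces $\operatorname{Hom}^j(E,G)$ and
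$$\operatorname{Hom}^j(E,E'[2])=\operatorname{Hom}^{-j}(E',E)^*$$
vanish for $j\ne0$. Thus $\Phi(\xi)$ is a morphism of vector bundles, and it is zero on every fiber. So $\Phi(\xi)=0$, and $\xi=0$ by Lemma 1.2. ∎

For a finite subset $\Sigma\subset\mathcal M_n$, consider the pairs $(E',E'')\in M_{n-1}\times M_{n+1}$ for which the composition map
$$\bigoplus_{E\in\Sigma}\operatorname{Hom}(E,E'')\otimes\operatorname{Hom}(E',E)\to\operatorname{Hom}(E',E'')\tag{3.2}$$
is surjective. By regularity, (3.2) is étale locally a morphism of vector bundles, so these pairs form a Zariski open set. By Lemma 3.1, these open sets cover $M_{n-1}\times M_{n+1}$ as $\Sigma$ varies. Hence there is a finite set $\Sigma_n$ for which (3.2) is surjective for all pairs. Put
$$O_n=\bigoplus_{E\in\Sigma_n}E.$$

**Lemma 3.2.** *If $G\in\mathcal C$ is $(n+1)$-regular, then the evaluation map $\operatorname{Hom}(O_n,G)\otimes O_n\to G$ is surjective in $\mathcal C$, and its kernel is $(n-1)$-regular.*

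*Proof.* We first show that every morphism $E'\to G$, with $E'\in\mathcal M_k$ and $k\le n-1$, factors through the evaluation map. For $k=n-1$, Lemma 3.1 writes it as a sum of compositions through $\mathcal M_{n+1}$, and we apply the surjectivity of (3.2). For $k<n-1$, Lemma 3.1 writes it as a sum of compositions through $\mathcal M_{n-1}$, which reduces to the previous case.

Let $I$ be the image and $Q$ the cokernel of the evaluation map. For $E'\in\mathcal M_k$ with $k\ll0$, the map $\operatorname{Hom}(E',G)\to\operatorname{Hom}(E',Q)$ is zero by the above. It is also surjective, because $I$ is $k$-regular. So $Q=0$ by Theorem 2.6(i).

The regularity of the kernel follows from the long exact sequence, since $O_n$ and $G$ are $(n-1)$-regular and the evaluation map is surjective on $\operatorname{Hom}(E',-)$ for $k\le n-1$. ∎

**Theorem 3.3.** *The sequence $L_n=O_{2n}$ is a polarization of $\mathcal C$, and its $\mathbb Z$-algebra is Koszul.*

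*Proof.* Condition (P1) follows from Theorem 2.6(i), and then (P2) follows from Lemma 3.2.

For the Koszul property we splice short exact sequences, in the spirit of [P1, section 2.3]. Fix $k$ and put $K_0=L_k$. This object is $(2k-1)$-regular. Lemma 3.2 gives inductively exact sequences
$$0\to K_j\to V_j\otimes L_{k-j}\to K_{j-1}\to0,\qquad V_j=\operatorname{Hom}(L_{k-j},K_{j-1}),$$
in which $K_j$ is $(2(k-j)-1)$-regular. Therefore the modules $N_j=\bigoplus_{n<k-j}\operatorname{Hom}(L_n,K_j)$ fit into exact sequences
$$0\to N_j\to V_j\otimes P_{k-j}\to N_{j-1}\to0.$$
Since $P_k/N_0$ is the simple quotient of $P_k$, they combine into the required resolution. ∎

### 3.2. Projectivity of K3 categories

**Theorem 3.4.** *For a smooth cubic fourfold $Y$ the following conditions are equivalent:*

*(i) $Y$ is special;*

*(ii) $\mathrm{Ku}(Y)$ is projective;*

*(iii) $\mathrm{Ku}(Y)\simeq D^b(\operatorname{cohproj}A)$ for a right coherent Koszul $\mathbb Z$-algebra $A$ whose modules $P_n$ form a polarization.*

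*Proof.* If $Y$ is special, then $\Lambda$ is indefinite and contains $A_2$. A frame exists by Proposition 2.1 or Proposition 2.2. Theorem 3.3 and (3.1) give (iii), and (iii) clearly implies (ii).

Assume (ii), and let $(L_n)$ be a polarization. Applying (P1) and (P2) to a nonzero object $G$, we find arbitrarily negative $n$ with $\chi(L_n,G)>0$. The classes of these $L_n$ are nonzero. By (P1), for each $m$ we have $\chi(L_n,L_m)\ge0$ for $n\ll0$. So we can choose inductively an infinite sequence of nonzero vectors in $\Lambda$ with pairwise nonpositive products. A Euclidean plane contains at most four such vectors. Hence $\Lambda$ is not positive definite, and $Y$ is special. ∎

Let $K\subset\mathbb R$ be a real quadratic field. We say that an autoequivalence $F$ of $\mathcal D$ is a *real multiplication by $K$* on a heart $\mathcal C$ if $F(\mathcal C)=\mathcal C$ and there is a nonzero homomorphism $r:\Lambda\to K$, nonnegative on $\mathcal C$, such that $r\circ F=\lambda r$ for a unit $\lambda>1$ of $K$. The ranks of objects are then dense in $\mathbb R_{\ge0}$, as they are for bundles on a noncommutative torus.

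**Theorem 3.5.** *Let $X$ be a projective K3 surface and $K$ a real quadratic field. There exist a heart $\mathcal C\subset D^b(X)$, a real multiplication $F$ by $K$ on it, and an object $L\in\mathcal C$ such that $(F^nL)$ is a polarization. The graded algebra*
$$A=\mathbb C\oplus\bigoplus_{n>0}\operatorname{Hom}(L,F^nL)$$
*is Koszul and right coherent, and*
$$\mathcal C\simeq\operatorname{cohproj}A,\qquad D^b(X)\simeq D^b(\operatorname{cohproj}A).$$
*If $\lambda$ is the unit by which $F$ multiplies ranks, then the Hilbert series of $A$ is*
$$1+\frac{(\dim A_1)\,t(1+t)}{(1-t)(1-\lambda t)(1-\lambda^{-1}t)}.$$

*Proof.* Take the frame of Proposition 2.1 with $v$ the class of a point. Since $g$ acts trivially on $\Lambda^*/\Lambda$, it extends by the identity on the transcendental lattice to an orientation preserving Hodge isometry of $\widetilde H$. Every such isometry is induced by an autoequivalence preserving $\operatorname{Stab}^\dagger$ (see [Ha]). Two points of $\operatorname{Stab}^\dagger$ with the same central charge differ by a cohomologically trivial autoequivalence [Br, Thm. 1.1 and section 13].

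Since $Z_i\circ g^{-1}=\lambda Z_{i/\lambda}$, there is therefore an autoequivalence $F_0$ that induces $g$ and carries the slicing of $\sigma_i$ to that of $\sigma_{i/\lambda}$. It preserves $\mathcal B$ and multiplies $r$ by $\lambda$. Hence it preserves $\mathcal T$, $\mathcal F$ and $\mathcal C$. The two-dimensional $\mathbb Q$-space $r(\Lambda_{\mathbb Q})$ is stable under $\lambda$, so a positive multiple of $r$ takes values in $K$.

By Lemma 2.5 we have $F_0\mathcal M_n=\mathcal M_{n+1}$, so we can take $\Sigma_n=F_0^n\Sigma_0$. Then $L_n=F^nL$ for $F=F_0^2$ and $L=O_0$. The $\mathbb Z$-algebra of this sequence is the one associated with the graded algebra $A$. Now apply Theorem 3.3 and (3.1).

Finally, $v^2=0$ gives $d(v)^2=2r(v)s(v)$. Let $\lambda$ now denote the multiplier of $F$. Regularity and (2.5) give, for $n>0$,
$$\dim A_n=|\Sigma_0|^2\,r(v)s(v)\,(\lambda^n+\lambda^{-n}-2).$$
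Summing this yields the Hilbert series. ∎

These algebras grow exponentially, so they are not Noetherian, by the theorem of Stephenson and Zhang [SZ]. When there is no isotropic class, no graded model can avoid this.

**Proposition 3.6.** *Assume that $\Lambda$ has no nonzero isotropic vectors. Let $F$ be an autoequivalence of $\mathcal D$ preserving a heart in which $(F^nL)$ is a polarization. Then the corresponding graded algebra has exponential growth, and hence is not Noetherian.*

*Proof.* Let $V\subset\Lambda$ be spanned by the classes of the $F^nL$. Since $V$ is anisotropic, it is nondegenerate and the isometry $F|_V$ is semisimple. The linear recurrent sequence $\chi(L,F^nL)$ has the same minimal polynomial as $F|_V$, and it equals $\dim\operatorname{Hom}(L,F^nL)$ for $n\gg0$. If it does not grow exponentially, then $F|_V$ has some finite order $k$, by Kronecker's theorem.

In that case $\sum_{j=1}^k\chi(F^jL,G)$ is a positive integer for every nonzero $G$ in the heart, by (P1) and (P2). So the heart has finite length. For a simple object $T$, (P2) shows that $F^nT$ is a quotient of $L$ for infinitely many $n$. Hence $T$ is periodic under $F$, and (P1) gives $\operatorname{Hom}^2(L,T)=0$. It follows that $\operatorname{Hom}^2(L,L)=0$, which contradicts Serre duality. ∎

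**Remark.** The proof of Theorem 3.5 shows that the algebra in Theorem 3.4 can be taken to be graded whenever $g$ is induced by an autoequivalence of $\mathrm{Ku}(Y)$ carrying the slicing of $\sigma_i$ to that of $\sigma_{i/\lambda}$. A derived Torelli theorem for Kuznetsov components was obtained by Guo and Zhang [GZ]. What is needed here is a version that keeps track of stability conditions. We have neither proved nor used such a version.
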